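# The subspace perturbation problem and the exact solvability threshold for the operator Riccati equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the spectrum of a self-adjoint operator consist of two parts at distance $d$, interlaced in any way. We prove that a self-adjoint perturbation $V$ with $\|V\|<d/2$ rotates the corresponding spectral subspaces by an angle of at most $\frac{\pi}{2}\|V\|/d$, and that this bound is attained for every such value of $\|V\|$. For off-diagonal perturbations we prove that the angle stays below $\pi/2$ whenever $\|V\|<\frac{\sqrt3}{2}d$. We also show that $\sqrt3/2$ is the exact constant for the existence of a bounded solution of the associated operator Riccati equation. This settles three problems of Kostrykin, Makarov and Motovilov.

## 1. Introduction

### 1.1 The problems and the best previous results

Motovilov [1] asked when the energy dependence can be removed from the spectral problem

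$$\bigl(A_1-B(A_2-z)^{-1}B^*\bigr)\psi=z\psi .\tag{1}$$

Here $A_1,A_2$ are self-adjoint operators in Hilbert spaces $\mathcal H_1,\mathcal H_2$, their spectra are at distance $d>0$, and $B:\mathcal H_2\to\mathcal H_1$ is bounded. He showed that $A_1+BX$ is an energy-independent Hamiltonian for (1) if $X$ solves the Riccati equation

$$XA_1-A_2X+XBX=B^* .\tag{2}$$

He solved (2) when the Hilbert–Schmidt norm of $B$ is less than $d/2$.

By a *solution* of (2) we mean a bounded operator $X:\mathcal H_1\to\mathcal H_2$ that maps $\operatorname{Dom}A_1$ into $\operatorname{Dom}A_2$ and satisfies (2) on $\operatorname{Dom}A_1$. The graph of a solution is an invariant subspace of

$$H=\begin{pmatrix}A_1&B\\B^*&A_2\end{pmatrix}.\tag{3}$$

The question is therefore part of the *subspace perturbation problem*, whose setting is as follows.

**Setting.** $A$ is a possibly unbounded self-adjoint operator in a complex Hilbert space, and

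$$\operatorname{spec}A=\sigma\cup\Sigma,\qquad \operatorname{dist}(\sigma,\Sigma)\ge d>0,$$

with $\sigma,\Sigma$ nonempty. The operator $V$ is bounded and self-adjoint, and $H=A+V$. We write $E_A$ for the spectral measure of $A$ and $\mathcal O_r(S)$ for the open $r$-neighbourhood of a set $S$. Put

$$P=E_A(\sigma),\qquad Q=E_H\bigl(\mathcal O_{d/2}(\sigma)\bigr),\qquad \theta(P,Q)=\arcsin\|P-Q\|.$$

The number $\theta(P,Q)$ is the maximal angle between the two spectral subspaces. We call $V$ *off-diagonal* if $PVP=P^\perp VP^\perp=0$, where $P^\perp=I-P$.

Sharp results are known when the convex hull of one of the sets $\sigma,\Sigma$ misses the other [2, 7, 8]. For sets in arbitrary position, the following problems have been open.

**Problem I** [6, 8, 10, 12]. Find the largest $c_{\rm opt}$ such that $\|V\|<c_{\rm opt}d$ implies $\theta(P,Q)<\pi/2$. Find the best function $f$ in the bound $\theta(P,Q)\le f(\|V\|/d)$.

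One has $c_{\rm opt}\le1/2$, and equality was conjectured. Successive lower bounds were $0.3889$ (Kostrykin–Makarov–Motovilov [6]), $0.4323$ (Makarov–Seelmann [9]), $0.4541$ (Albeverio–Motovilov [10]) and $0.4548$ (Seelmann [12]). The best upper bound on $f$ is also in [12]. It equals $\frac12\arcsin(\pi x)$ for $x\le 4/(\pi^2+4)$ and reaches $\pi/2$ at $x=0.4548\ldots$

**Problem II** [8]. Find the corresponding constant $c_{\rm off}$ for off-diagonal $V$.

In [8] it was shown that $c_{\rm off}\le\sqrt3/2=0.8660\ldots$, and equality was conjectured. The best lower bound was $0.6940$ (Seelmann [13]).

**Problem III** [7]. Find the largest $c_{\rm Ric}$ such that $\|B\|<c_{\rm Ric}d$ implies that (2) has a solution.

It was known that $c_{\rm off}\le c_{\rm Ric}\le\sqrt2$ (see [5, 7]). The conjectured value recorded in [7] is $\sqrt3/2$.

### 1.2 New results

We solve all three problems.

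**Theorem A.** *If $\|V\|<d/2$, then*

$$\theta(P,Q)\le\frac\pi2\,\frac{\|V\|}{d}<\frac\pi4 .$$

*For every value of $\|V\|/d$ in $[0,1/2)$ there is an example with equality in the first inequality, and with $V$ off-diagonal. Hence $c_{\rm opt}=1/2$ and $f(x)=\pi x/2$.*

**Theorem B.** *If $V$ is off-diagonal and $\|V\|<\frac{\sqrt3}{2}d$, then*

$$\theta(P,Q)\le\frac\pi2\sqrt{\frac{\|V\|^2}{d^2}+\frac14}<\frac\pi2 .$$

*Hence $c_{\rm off}=\sqrt3/2$.*

**Theorem C.** *One has $c_{\rm Ric}=\sqrt3/2$. More precisely, let $d=\operatorname{dist}(\operatorname{spec}A_1,\operatorname{spec}A_2)$.*

*(a) If $\|B\|<\frac{\sqrt3}2d$, then (2) has a solution $X$ whose graph is the spectral subspace of the operator (3) for the set $\mathcal O_{d/2}(\operatorname{spec}A_1)$. It satisfies*

$$\|X\|\le\tan\Bigl(\tfrac\pi2\sqrt{\|B\|^2/d^2+1/4}\Bigr).$$

*If $\|B\|<d/2$, it satisfies the sharp bound $\|X\|\le\tan\frac{\pi\|B\|}{2d}<1$.*

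*The operator (3) is similar to $(A_1+BX)\oplus(A_2-B^*X^*)$. For $z\in\mathcal O_{d/2}(\operatorname{spec}A_1)$, equation (1) is equivalent to $(A_1+BX)\psi=z\psi$.*

*(b) For every $c>\sqrt3/2$ there are bounded $A_1,A_2,B$ on separable spaces, with $\|B\|<cd$, for which (2) has no solution.*

Part (b) does not follow from the known closing of spectral gaps at $\sqrt3/2$, because the graph of a solution need not be any prescribed spectral subspace.

Theorems A, B and C(a) all rest on the following inequality.

**Theorem D.** *Let $A$ be any self-adjoint operator and let $V$ be bounded and self-adjoint. If $S,T\subset\mathbb R$ are Borel sets with $\operatorname{dist}(S,T)\ge\delta>\|V\|$, then*

$$\|E_A(S)E_{A+V}(T)\|\le\sin\Bigl(\frac\pi2\,\frac{\|V\|}{\delta}\Bigr).$$

*Equality is possible for every value of $\|V\|/\delta$ in $[0,1)$.*

The classical estimate of Bhatia, Davis and McIntosh [3] has $\frac\pi2\|V\|/\delta$ on the right. McEachin [4] showed that its constant $\pi/2$ cannot be lowered. That estimate gives no information once $\|V\|\ge2\delta/\pi$, whereas Theorem D is nontrivial for all $\|V\|<\delta$.

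### 1.3 Method

Theorem D comes from a nonlinear version of Bohr's inequality for functions with a spectral gap. We prove that version by comparing with an extremal function and counting zeros. This is a classical technique for inequalities of this type; compare Hörmander [14].

Theorem A follows from Theorem D by the reflection argument of Davis and Kahan [2], which Seelmann [11] used for interlaced spectra.

For Theorem B we write the reflection $2Q-I$ as a product of two reflections. Each factor is controlled by Theorem A, applied to a different unperturbed operator. For $\sigma$ in a single gap of $\Sigma$, the two sides of $\sigma$ were already treated separately in [8].

## 2. Elementary facts

We use the standard identity

$$\|P-R\|=\max\{\|PR^\perp\|,\|P^\perp R\|\}\tag{4}$$

for orthogonal projections $P,R$. We also use that $\operatorname{spec}(A+V)$ lies in the closed $\|V\|$-neighbourhood of $\operatorname{spec}A$ when $A$ is self-adjoint and $V$ is bounded.

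For unit vectors $x,y$ put

$$\angle(x,y)=\arccos\operatorname{Re}\langle x,y\rangle=2\arcsin\tfrac12\|x-y\|.$$

This is the geodesic distance on the unit sphere of the underlying real Hilbert space, so it is a metric. Consequently

$$\rho(U,W)=\sup_{\|x\|=1}\angle(Ux,Wx)=2\arcsin\tfrac12\|U-W\|$$

is a metric on the unitary group. It is invariant under left and right multiplication, so

$$\rho(U_1U_2,W_1W_2)\le\rho(U_1,W_1)+\rho(U_2,W_2).\tag{5}$$

For orthogonal projections $P,R$ we have

$$\rho(2P-I,\,2R-I)=2\,\theta(P,R).\tag{6}$$

## 3. A nonlinear Bohr inequality

For an integer $N\ge1$, let $\mathcal G_N$ be the real vector space of continuous $2\pi N$-periodic functions $F:\mathbb R\to\mathbb R$ such that

$$\int_0^{2\pi N}F(t)e^{-int/N}\,dt=0\qquad\text{for all integers }n\text{ with }|n|<N.$$

These functions have no frequencies in $(-1,1)$. The first lemma is the Sturm–Hurwitz theorem, with its usual proof (see [15]).

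**Lemma 1.** *Every $F\in\mathcal G_N$ has at least $2N$ zeros on $\mathbb R/2\pi N\mathbb Z$.*

*Proof.* Suppose $F$ has fewer zeros. Then it changes sign at an even number $2m\le2N-2$ of points $t_1,\dots,t_{2m}$. Put

$$p(t)=\prod_{j=1}^{2m}\sin\frac{t-t_j}{2N},$$

with $p=1$ if $m=0$. This is a linear combination of the functions $e^{int/N}$ with $|n|\le m<N$, so $\int_0^{2\pi N}Fp\,dt=0$. But $p$ changes sign exactly where $F$ does. Thus $Fp$ has constant sign and only finitely many zeros in a period, a contradiction. ∎

Let $\tau$ be the $2\pi$-periodic triangular wave with

$$\tau(t)=\frac\pi2-|t|\qquad(|t|\le\pi).$$

It satisfies $\tau(t+\pi)=-\tau(t)$.

**Lemma 2.** *Let $\beta:\mathbb R\to[-\pi/2,\pi/2]$ be Lipschitz with constant $v<1$, and suppose that $\sin\beta\in\mathcal G_N$. Then $\beta(0)\le\pi v/2$.*

*Proof.* Suppose not, and choose $w\in(v,1)$ with $\beta(0)>\pi w/2$.

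The function $\sin(w\tau)$ is $2\pi$-periodic and changes sign under translation by $\pi$. Its frequencies are therefore odd integers, and it belongs to $\mathcal G_N$. Hence

$$F=\sin\beta-\sin(w\tau)\in\mathcal G_N.$$

Both $\beta$ and $w\tau$ take values in $[-\pi/2,\pi/2]$, where the sine is injective. So the zeros of $F$ are those of $\beta-w\tau$.

Since $w>v$, the function $\beta-w\tau$ is strictly monotone on each interval $[k\pi,(k+1)\pi]$, and has at most one zero there. A period consists of $2N$ such intervals. Two of them contain no zero, because

$$\beta(t)\ge\beta(0)-v|t|>w\Bigl(\frac\pi2-|t|\Bigr)=w\tau(t)\qquad(|t|\le\pi).$$

So $F$ has at most $2N-2$ zeros in a period, contradicting Lemma 1. ∎

## 4. Proof of the inequality in Theorem D

By scaling, assume $\delta=1$. Put $H=A+V$ and $v=\|V\|<1$.

**Step 1: spectra in a lattice.** Suppose that the spectra of $A$ and $H$ lie in $N^{-1}\mathbb Z$. Take unit vectors $x\in\operatorname{Ran}E_A(S)$ and $y\in\operatorname{Ran}E_H(T)$. If either range is zero, there is nothing to prove. Put

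$$h(t)=\operatorname{Re}\langle e^{itA}x,e^{itH}y\rangle .$$

Expand $x$ in eigenvectors of $A$ and $y$ in eigenvectors of $H$. Truncating the expansions shows that $h$ is a uniform limit of trigonometric polynomials with frequencies $\pm(\lambda-\mu)$, where $\lambda\in S\cap N^{-1}\mathbb Z$ and $\mu\in T\cap N^{-1}\mathbb Z$. Since $|\lambda-\mu|\ge1$, we get $h\in\mathcal G_N$.

Consider the curve $z(t)=e^{-itH}e^{itA}x$ on the unit sphere. Duhamel's formula

$$z(t)-z(s)=-i\int_s^te^{-iuH}Ve^{iuA}x\,du$$

gives $\|z(t)-z(s)\|\le v|t-s|$. Dividing the interval between $s$ and $t$ into $m$ equal parts, we obtain

$$\angle(z(t),z(s))\le\lim_{m\to\infty}2m\arcsin\frac{v|t-s|}{2m}=v|t-s|.$$

By the triangle inequality, the function

$$\beta(t)=\arcsin h(t)=\frac\pi2-\angle(z(t),y)$$

is Lipschitz with constant $v$. Lemma 2 gives $\operatorname{Re}\langle x,y\rangle=h(0)\le\sin(\pi v/2)$. The supremum of the left side over $x$ and $y$ is $\|E_A(S)E_H(T)\|$.

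**Step 2: the general case.** Let $q(\lambda)=\lfloor N\lambda\rfloor/N$. The operators $q(A)$ and $q(H)$ are self-adjoint on $\operatorname{Dom}A$ and have spectra in $N^{-1}\mathbb Z$. They differ by a bounded operator of norm at most $v+2/N$.

The function $q$ is nondecreasing and $q(\lambda+1)=q(\lambda)+1$. Hence $\operatorname{dist}(q(S),q(T))\ge1$. Moreover,

$$E_A(S)\le E_{q(A)}(q(S)),\qquad E_H(T)\le E_{q(H)}(q(T)).$$

For $N$ so large that $v+2/N<1$, Step 1 gives

$$\|E_A(S)E_H(T)\|\le\sin\bigl(\tfrac\pi2(v+2/N)\bigr).$$

Now let $N\to\infty$. ∎

## 5. Proof of Theorem A

### 5.1 A double angle estimate

**Lemma 3.** *Let $A$, $d$, $P$ be as in the Setting. Let $R$ be an orthogonal projection that maps $\operatorname{Dom}A$ into itself. Suppose that $\|(AR-RA)x\|\le v\|x\|$ for all $x\in\operatorname{Dom}A$, where $v<d/2$. Then*

$$\sin 2\theta(P,R)\le\sin(\pi v/d).$$

*Proof.* The reflection $K=2R-I$ maps $\operatorname{Dom}A$ onto itself, and

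$$KAK-A=2K(AR-RA)\quad\text{on }\operatorname{Dom}A .$$

So $KAK$ is a self-adjoint perturbation of $A$ of norm at most $2v<d$. Also $E_{KAK}(\Sigma)=KP^\perp K$. Theorem D gives

$$2\|PRP^\perp\|=\|PKP^\perp K\|\le\sin(\pi v/d).\tag{7}$$

Put $M=PRP^\perp=-PR^\perp P^\perp$, and let $C_1=PR^\perp P$ and $C_2=P^\perp RP^\perp$. Then

$$MM^*=C_1-C_1^2,\qquad M^*M=C_2-C_2^2.$$

Write $\theta=\theta(P,R)$. By (4), the number $\sin^2\theta$ is the norm of one of the positive operators $C_1,C_2$, so it belongs to the spectrum of that operator. Hence $\|M\|^2\ge\sin^2\theta-\sin^4\theta$, that is, $\sin2\theta\le2\|M\|$. Now use (7). ∎

### 5.2 The upper bound

Let $v=\|V\|<d/2$. For $0\le s\le1$ put

$$Q_s=E_{A+sV}\bigl(\mathcal O_{d/2}(\sigma)\bigr),\qquad\theta_s=\theta(P,Q_s).$$

The spectrum of $A+sV$ lies in the union of the closed $v$-neighbourhoods of $\sigma$ and $\Sigma$. These are at distance at least $d-2v>0$. By Theorem D and (4),

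$$\|Q_s-Q_{s'}\|\le\frac\pi2\,\frac{|s-s'|\,v}{d-2v}$$

when $|s-s'|$ is small. So $\theta_s$ is continuous in $s$.

The projection $Q_s$ preserves $\operatorname{Dom}A$ and commutes with $A+sV$. Hence, on $\operatorname{Dom}A$,

$$AQ_s-Q_sA=s\,\bigl(Q_sVQ_s^\perp-Q_s^\perp VQ_s\bigr).$$

The right side is an off-diagonal block operator with respect to $Q_s$, so its norm is at most $v$. Lemma 3 gives

$$\sin2\theta_s\le\sin(\pi v/d)<1\qquad(0\le s\le1).$$

Thus $\theta_s$ never equals $\pi/4$. Since $\theta_0=0$, continuity gives $\theta_1<\pi/4$. The same inequality then yields $2\theta_1\le\pi v/d$. ∎

### 5.3 Equality in Theorems A and D

In $L^2(\mathbb R/2\pi\mathbb Z)$ let $A=-i\,d/dt$, with $\sigma=2\mathbb Z$ and $\Sigma=2\mathbb Z+1$. These sets are at distance $1$. The reflection $J=2P-I$ is translation by $\pi$.

For $0\le v<1$, let $U$ be multiplication by $e^{iv\tau}$. Then $UAU^*=A+V$, where $V$ is multiplication by $-v\tau'$. We have $\|V\|=v$. Since $\tau(t+\pi)=-\tau(t)$, we also have $JV=-VJ$, so $V$ is off-diagonal.

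The spectrum of $A+V$ is $\mathbb Z$, and $Q=E_{A+V}(\sigma)=UPU^*$. Therefore $2Q-I=UJU^*=U^2J$, and

$$\|P-Q\|=\tfrac12\|I-U^2\|=\max_t|\sin(v\tau(t))|=\sin\frac{\pi v}2 .$$

This is equality in Theorem A when $v<1/2$. By (4), it is also equality in Theorem D for $(S,T)=(\sigma,\Sigma)$ or $(S,T)=(\Sigma,\sigma)$, for every $v<1$. ∎

*Remark.* The function $\pi x/2$ is also optimal for finite matrices of unrestricted size. Let $v<1/2$, and let $V_m$ be the compression of $V$ to the modes $e^{int}$ with $|n|\le m$. Then $A+V_m\to A+V$ in the strong resolvent sense. The corresponding spectral projections $Q^{(m)}$ and $Q$ are given by one bounded continuous function of these operators, so $Q^{(m)}\to Q$ strongly. Hence $\liminf\|P-Q^{(m)}\|\ge\sin(\pi v/2)$, and $P-Q^{(m)}$ acts only on the modes $|n|\le m$.

## 6. Proof of Theorem B

By scaling, assume $d=1$. Put

$$v=\|V\|,\qquad r=\sqrt{v^2+\tfrac14}<1,\qquad J=2P-I,\qquad A_\pm=A\pm\tfrac12J .$$

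Since $V$ is off-diagonal, $VJ=-JV$. Thus $(V\mp\frac12J)^2=V^2+\frac14I$, and

$$\|H-A_\pm\|=r<1.\tag{8}$$

We regard $H$ as a perturbation of both $A_+$ and $A_-$.

**Step 1: the spectra of $A_\pm$.** The sets $\sigma$ and $\Sigma$ are closed. Call a bounded component of $\mathbb R\setminus\operatorname{spec}A$ a *separating gap* if one endpoint is in $\sigma$ and the other is in $\Sigma$. Separating gaps have length at least $1$, and there is one between any point of $\sigma$ and any point of $\Sigma$.

The separating gaps therefore cut $\operatorname{spec}A$ into clusters $\Lambda_k$. We index these from left to right by a finite or infinite set of consecutive integers containing $0$, so that

$$\Lambda_k\subset\sigma\ \text{ for even }k,\qquad\Lambda_k\subset\Sigma\ \text{ for odd }k.$$

Let $(a_k,b_k)$ be the gap between $\Lambda_k$ and $\Lambda_{k+1}$, and let $t_k$ be its midpoint. Put $D_k=(t_{k-1},t_k)$, with an infinite endpoint if there is no further cluster on that side. Then $\mathcal O_{1/2}(\Lambda_k)\subset D_k$.

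The spectrum of $A_\pm$ is the union of the sets

$$\Lambda_k^\pm=\Lambda_k\pm\tfrac12(-1)^k\subset\overline{D_k}.$$

Let $k$ be odd. In passing from $A$ to $A_+$, the cluster $\Lambda_k$ moves left by $\frac12$ and $\Lambda_{k+1}$ moves right by $\frac12$. Every other cluster starts in $(-\infty,a_k-1]\cup[b_k+1,\infty)$ and moves by $\frac12$. The same holds for even $k$ and $A_-$. Therefore

$$\begin{aligned}(a_k-\tfrac12,\,b_k+\tfrac12)\cap\operatorname{spec}A_+&=\emptyset\quad\text{for odd }k,\\(a_k-\tfrac12,\,b_k+\tfrac12)\cap\operatorname{spec}A_-&=\emptyset\quad\text{for even }k.\end{aligned}\tag{9}$$

The interval in (9) contains $(t_k-1,t_k+1)$.

**Step 2: the spectrum of $H$.** We need the known inclusion

$$\operatorname{spec}H\subset\mathcal O_{1/2}(\operatorname{spec}A)\tag{10}$$

(see [8]), which has a short proof here. Let $\lambda\in\mathbb R$ satisfy $\operatorname{dist}(\lambda,\operatorname{spec}A)\ge\frac12$.

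If $\lambda$ lies in a separating gap, then by (9) it is at distance at least $1$ from the spectrum of $A_+$ or of $A_-$. By (8), $\lambda\notin\operatorname{spec}H$.

Otherwise, the distances from $\lambda$ to the sets $\sigma$ and $\Sigma$ are at least $\frac12$ and $\frac32$, in some order. The operator $L=V(A-\lambda)^{-1}$ is off-diagonal, and its two blocks have norms at most $2v$ and $\frac23v$. So $\|L^2\|\le\frac43v^2<1$, and $H-\lambda=(I+L)(A-\lambda)$ is boundedly invertible. This proves (10).

**Step 3: factoring the reflections.** Let $\chi_+,\chi_-:\mathbb R\to\{1,-1\}$ be the right-continuous step functions determined as follows:

- both equal $1$ on $D_0$;
- $\chi_+$ changes sign exactly at the points $t_k$ with $k$ odd;
- $\chi_-$ changes sign exactly at the points $t_k$ with $k$ even.

Their product equals $(-1)^k$ on $D_k$. It therefore equals $1$ on $\mathcal O_{1/2}(\sigma)$ and $-1$ on $\mathcal O_{1/2}(\Sigma)$. Using (10), we get

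$$2P-I=\chi_+(A)\chi_-(A),\qquad 2Q-I=\chi_+(H)\chi_-(H).\tag{11}$$

By (9), every jump of $\chi_\pm$ is at distance at least $1$ from $\operatorname{spec}A_\pm$. In particular, $\Lambda_k^\pm$ is a subset of $\overline{D_k}$ containing no jump of $\chi_\pm$. So $\chi_\pm$ has the same constant value on $\Lambda_k^\pm$ as on $\Lambda_k$, and

$$\chi_\pm(A_\pm)=\chi_\pm(A).\tag{12}$$

**Step 4: estimating each factor.** We claim that

$$\rho\bigl(\chi_\pm(A),\chi_\pm(H)\bigr)\le\frac{\pi r}2 .\tag{13}$$

Let $\sigma_\pm$ and $\Sigma_\pm$ be the subsets of $\operatorname{spec}A_\pm$ on which $\chi_\pm$ equals $1$ and $-1$, respectively. By the position of the jumps, $\chi_\pm=1$ on $\mathcal O_1(\sigma_\pm)$ and $\chi_\pm=-1$ on $\mathcal O_1(\Sigma_\pm)$. By (8), these two neighbourhoods cover $\operatorname{spec}H$. Thus

$$\chi_\pm(A_\pm)=2E_{A_\pm}(\sigma_\pm)-I,\qquad\chi_\pm(H)=2E_H\bigl(\mathcal O_1(\sigma_\pm)\bigr)-I.$$

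The set $\sigma_\pm$ contains $\Lambda_0^\pm$. If $\Sigma_\pm$ is empty, both operators equal $I$ and (13) follows from (12).

Otherwise $\operatorname{dist}(\sigma_\pm,\Sigma_\pm)\ge2$, since the two neighbourhoods are disjoint. By (8), Theorem A applies to $A_\pm$ and $H$ with $d=2$. It bounds the angle between the two projections by $\pi r/4$. With (6) and (12), this proves (13).

**Step 5: conclusion.** By (6), (11), (5) and (13),

$$2\theta(P,Q)\le\rho\bigl(\chi_+(A),\chi_+(H)\bigr)+\rho\bigl(\chi_-(A),\chi_-(H)\bigr)\le\pi r .$$

This is the bound in Theorem B. The inequality $c_{\rm off}\le\sqrt3/2$ is known from [8], and also follows from Theorem C(b). ∎

## 7. Proof of Theorem C(a)

Put $A=A_1\oplus A_2$, $\sigma=\operatorname{spec}A_1$ and $\Sigma=\operatorname{spec}A_2$. The operator (3) is $A+V$, with $V$ off-diagonal and $\|V\|=\|B\|$. By Theorem B, $\theta=\theta(P,Q)<\pi/2$.

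The passage from this fact to the Riccati equation is standard (compare [5]). We include it to cover unbounded $A_1$ and $A_2$.

The operator $G=I-(P-Q)^2$ is invertible and commutes with $P$ and $Q$. Put

$$W=QP+Q^\perp P^\perp,\qquad Y=WG^{-1}.$$

Direct multiplication gives

$$W^*W=WW^*=G,\qquad PG=PQP,\qquad P^\perp G=P^\perp Q^\perp P^\perp .$$

It follows that $Y^{-1}=W^*$, that $YP=QY$, and that

$$Y=\begin{pmatrix}I&-X^*\\X&I\end{pmatrix},\qquad X=P^\perp QPG^{-1}\big|_{\mathcal H_1}.$$

So $\operatorname{Ran}Q=Y\mathcal H_1$ is the graph of $X$. From $Y^*Y=G^{-1}$ we get $1+\|X\|^2=\cos^{-2}\theta$, that is, $\|X\|=\tan\theta$. The stated norm bounds now follow from Theorems A and B, and the sharpness claim follows from §5.3.

We next check domains. The projections $P$ and $Q$ preserve $\operatorname{Dom}A=\operatorname{Dom}H$ and have bounded commutators with $A$. The same is then true of $C=(P-Q)^2$. We have $\|C\|<1$ and

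$$\|AC^n-C^nA\|\le n\|C\|^{n-1}\|AC-CA\|.$$

Since $A$ is closed, $G^{-1}=\sum_{n\ge0}C^n$ preserves $\operatorname{Dom}A$. Hence both $Y$ and $Y^{-1}=W^*$ preserve $\operatorname{Dom}A$. In particular, $X$ maps $\operatorname{Dom}A_1$ into $\operatorname{Dom}A_2$.

The operator $Y^{-1}HY$ has domain $\operatorname{Dom}A$ and commutes with $P$, so it has the form $Z_1\oplus Z_2$. Comparing entries in $HY=Y(Z_1\oplus Z_2)$ gives

$$Z_1=A_1+BX,\qquad Z_2=A_2-B^*X^*,\qquad B^*+A_2X=XZ_1 .$$

The last identity is (2).

Finally, let $z\in\mathcal O_{d/2}(\sigma)$. Then $A_2-z$ is invertible, so $\psi$ solves (1) if and only if it is the first component of a vector in $\ker(H-z)$. This kernel lies in $\operatorname{Ran}Q=Y\mathcal H_1$, and therefore equals $\{(\psi,X\psi):Z_1\psi=z\psi\}$. ∎

## 8. Proof of Theorem C(b)

We form a chain of $2\times2$ blocks of infinite multiplicity. A small perturbation then mixes one eigenspace of each block with one eigenspace of the next. The graph of a solution would have to contain these mixed spaces alternately, and the two ends of the chain make this impossible.

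**The chain.** Fix an even integer $N\ge4$. Define

$$r_j=r_{2N+1-j}=\frac12+\frac j{2N}\quad(0\le j\le N),\qquad c_j=\begin{cases}1,&0\le j\le N,\\-1,&N<j\le2N+1.\end{cases}$$

For $0\le j\le2N+1$, consider on a copy $\mathbb C_j^2$ of $\mathbb C^2$ the matrix

$$M_j=\begin{pmatrix}c_j-\frac12&g_j\\g_j&c_j+\frac12\end{pmatrix},\qquad g_j=\sqrt{r_j^2-\tfrac14}\le\frac{\sqrt3}2 .$$

Its eigenvalues are

$$\lambda_j=c_j\bigl(1+(-1)^jr_j\bigr),\qquad\mu_j=c_j\bigl(1-(-1)^jr_j\bigr).$$

Let $u_j,w_j\in\mathbb C^2_j$ be orthonormal eigenvectors for $\lambda_j,\mu_j$, respectively. We have

$$|\lambda_{j+1}-\mu_j|\le\frac1{2N}\qquad(0\le j\le2N).\tag{14}$$

Indeed, for $j\ne N$ the left side equals $|r_{j+1}-r_j|$. For $j=N$ we have $\mu_N=\lambda_{N+1}=0$, because $N$ is even and $r_N=r_{N+1}=1$.

At the ends of the chain,

$$M_0=\operatorname{diag}\bigl(\tfrac12,\tfrac32\bigr),\quad\mu_0=\tfrac12,\qquad M_{2N+1}=\operatorname{diag}\bigl(-\tfrac32,-\tfrac12\bigr),\quad\lambda_{2N+1}=-\tfrac12 .$$

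So we may take $w_0=(1,0)$ and $u_{2N+1}=(0,1)$.

Let $\ell^2$ have the orthonormal basis $(e_n)_{n\ge0}$, and put

$$\mathcal H=\bigoplus_{j=0}^{2N+1}\mathbb C_j^2\otimes\ell^2,\qquad H^0=\bigoplus_{j=0}^{2N+1}M_j\otimes I .$$

Split $\mathcal H=\mathcal H_1\oplus\mathcal H_2$ according to the first and second coordinates in each $\mathbb C_j^2$. The diagonal blocks of $H^0$ have spectra $\{-\frac32,\frac12\}$ and $\{-\frac12,\frac32\}$. Its off-diagonal block has norm $\sqrt3/2$.

**The perturbation.** The space $\mathcal H$ is the orthogonal sum of the $H^0$-invariant subspaces

$$\mathcal E_j=(w_j\otimes\ell^2)\oplus(u_{j+1}\otimes\ell^2)\quad(0\le j\le2N)$$

and

$$\mathcal E_*=(u_0\otimes\ell^2)\oplus(w_{2N+1}\otimes\ell^2).$$

On $\mathcal E_*$ the spectrum of $H^0$ is $\{\pm\frac32\}$.

Choose pairwise disjoint closed intervals

$$\Delta_j\subset\bigl[\mu_j-\tfrac1{2N},\,\mu_j+\tfrac1{2N}\bigr]\qquad(0\le j\le 2N)$$

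of positive length $|\Delta_j|$, none containing $\pm\frac32$. The functions

$$\varphi_n(\xi)=|\Delta_j|^{-1/2}e^{2\pi in\xi/|\Delta_j|}\qquad(n\in\mathbb Z)$$

form an orthonormal basis of $L^2(\Delta_j)$. Identify $\mathcal E_j$ with $L^2(\Delta_j)$ by

$$w_j\otimes e_n\leftrightarrow\varphi_n,\qquad u_{j+1}\otimes e_n\leftrightarrow\varphi_{-n-1}\qquad(n\ge0).$$

Define $H$ to be multiplication by $\xi$ on each $\mathcal E_j$, and to equal $H^0$ on $\mathcal E_*$. Then $H$ is bounded and self-adjoint, and $\mathcal E_j=\operatorname{Ran}E_H(\Delta_j)$.

On $\mathcal E_j$, both $H$ and $H^0$ are within $\frac1{2N}$ of $\mu_jI$, by the choice of $\Delta_j$ and by (14). Hence $\|H-H^0\|\le1/N$.

Write $H$ in the form (3) with respect to $\mathcal H_1\oplus\mathcal H_2$. This defines $A_1,A_2,B$, and

$$d=\operatorname{dist}(\operatorname{spec}A_1,\operatorname{spec}A_2)\ge1-\frac2N,\qquad\|B\|\le\frac{\sqrt3}2+\frac1N .$$

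Given $c>\sqrt3/2$, we therefore have $\|B\|<cd$ for large $N$.

**There is no solution.** Suppose $X$ solves (2). Its graph $\mathcal L$ is invariant under $H$, and so reduces $H$. Since $\mathcal E_j$ is a spectral subspace of $H$,

$$\mathcal E_j=(\mathcal E_j\cap\mathcal L)\oplus(\mathcal E_j\cap\mathcal L^\perp).\tag{15}$$

The space $\mathcal L^\perp$ is the graph of $-X^*$ over $\mathcal H_2$. With $\kappa=(1+\|X\|^2)^{-1/2}>0$, the two graph representations give

$$\begin{aligned}\operatorname{dist}(f,\mathcal L)&\ge\kappa\|f\|\quad\text{for }f\in\mathcal H_2,\\\operatorname{dist}(f,\mathcal L^\perp)&\ge\kappa\|f\|\quad\text{for }f\in\mathcal H_1.\end{aligned}\tag{16}$$

*Claim.* Let $\mathcal M$ be $\mathcal L$ or $\mathcal L^\perp$. If $\mathcal M\cap\mathcal E_j\ne\{0\}$, then there are unit vectors $k_m\in\ell^2$ with $\operatorname{dist}(w_j\otimes k_m,\mathcal M)\to0$.

To prove the claim, take a unit vector $f\in\mathcal M\cap\mathcal E_j$. The unit vectors $f_m=\exp(2\pi imH/|\Delta_j|)f$ also lie in $\mathcal M\cap\mathcal E_j$. The coefficients of $f_m$ in the basis $(\varphi_n)$ are those of $f$, shifted $m$ places to the right. So the component of $f_m$ in $u_{j+1}\otimes\ell^2$ tends to $0$ as $m\to+\infty$. Normalizing the component in $w_j\otimes\ell^2$ gives the required vectors.

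Since $w_0\otimes\ell^2\subset\mathcal H_1$, the claim and (16) give $\mathcal L^\perp\cap\mathcal E_0=\{0\}$. By (15), $\mathcal E_0\subset\mathcal L$.

Now let $1\le j\le2N$, and suppose that $\mathcal E_{j-1}\subset\mathcal M$, where $\mathcal M$ is $\mathcal L$ or $\mathcal L^\perp$. Then $u_j\otimes\ell^2\subset\mathcal M$.

If $\mathcal M\cap\mathcal E_j\neq\{0\}$, take $k_m$ from the claim. Since $u_j$ and $w_j$ span $\mathbb C_j^2$, we get

$$\operatorname{dist}(\zeta\otimes k_m,\mathcal M)\to0\qquad\text{for every }\zeta\in\mathbb C_j^2 .$$

One of the choices $\zeta=(1,0)$, $\zeta=(0,1)$ contradicts (16). So $\mathcal M\cap\mathcal E_j=\{0\}$, and (15) gives $\mathcal E_j\subset\mathcal M^\perp$.

By induction, $\mathcal E_j\subset\mathcal L$ for all even $j$. In particular,

$$u_{2N+1}\otimes\ell^2\subset\mathcal E_{2N}\subset\mathcal L .$$

But $u_{2N+1}\otimes\ell^2\subset\mathcal H_2$, which contradicts (16). ∎

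## 9. Concluding remarks

**Semidefinite perturbations.** If $V\ge0$ and $\|V\|<d$, then Theorem A applies to the perturbation $V-\frac12\|V\|I$. It gives

$$\theta\bigl(P,\,E_{A+V}(\sigma+[0,\|V\|])\bigr)\le\frac{\pi}{4}\,\frac{\|V\|}{d}.$$

So in this case too the angle stays below $\pi/4$ in the whole range where the gaps are guaranteed to remain open.

**What is not determined here.** For off-diagonal perturbations, Theorem A gives the optimal angle bound when $x=\|V\|/d<1/2$. For $1/2\le x<\sqrt3/2$, §5.3 and Theorem B place the optimal bound between $\frac\pi2x$ and $\frac\pi2\sqrt{x^2+1/4}$, and we do not find it exactly. We also do not decide whether (2) is always solvable at the endpoint $\|B\|=\frac{\sqrt3}2d$. Neither question affects the values of $c_{\rm opt}$, $c_{\rm off}$ and $c_{\rm Ric}$.
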